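\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ind}{\operatorname{ind}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Fractional obstacle problems and Sard theorems]{Fractional obstacle problems,\\ semialgebraic approximation and Sard theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

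\begin{abstract}
Let $0<s<1/2$ and $n\geq1$. We study the thin obstacle problem that describes the blow-ups in the obstacle problem for a fractional power $L^s$ of an elliptic operator in $\R^n$. We show that, locally and up to an error $\eps$, the set of all its solutions is a union of $\eps^{-o(1)}$ semialgebraic sets of bounded complexity. No classification or uniqueness of blow-ups is used. As a consequence, in every dimension, the set of admissible frequencies has Minkowski dimension zero in each bounded interval. We also show that, along a monotone family of solutions with a smooth obstacle, degenerate free boundary points occur only for a set of parameters of Hausdorff dimension zero. The proof combines a three balls inequality for differences of solutions, a Newton scheme and an entropy bound for sequences of rescalings.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
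\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $L=-\dive_x(A(x)\nabla_x)$ be a uniformly elliptic operator in a domain of $\R^n$. A motivating example for the Schauder theory of $L^s$ of Caffarelli and Stinga \cite{CSt} is the obstacle problem $\min\{L^su,u-\varphi\}=0$. The extension problem \cite{CSi,ST} turns it into a local problem in the variables $X=(x,y)\in\R^{n+1}$. After freezing the coefficients and subtracting the obstacle one arrives at
\begin{equation}\label{problem}
\begin{cases}
u\geq0,&\hbox{on}~\{y=0\},\\
\LL u\leq0,&\hbox{everywhere},\\
\LL u=0,&\hbox{outside}~\Lambda(u):=\{u=0\}\cap\{y=0\},
\end{cases}
\qquad \LL u:=\dive(|y|^a\nabla u),\quad a:=1-2s.
\end{equation}
A \emph{solution} will mean a weak solution of \eqref{problem} that is even in $y$. For the linear equation the frozen problem is completely understood. For \eqref{problem} even the possible orders of vanishing are unknown. They form the set of \emph{admissible frequencies}
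$$\mathcal{A}_{n,s}:=\{\lambda\geq0:\hbox{there is a nonzero solution in $\R^{n+1}$, homogeneous of degree }\lambda\}.$$
This set is explicit for $n=1$. Describing it for $n\geq2$ is a central open problem, see \cite{CC,FSa2}. Our main result says that it is as small as a discrete set from the point of view of dimension.

\begin{thm}[Admissible frequencies]\label{thm:freq}
Let $n\geq1$ and $0<s<1/2$. For all $\lambda_0,\eta>0$ there is $C$ such that, for $0<\eps<1$, the set $\mathcal{A}_{n,s}\cap[0,\lambda_0]$ can be covered by $C\eps^{-\eta}$ intervals of length $\eps$. In particular, $\mathcal{A}_{n,s}$ is nowhere dense and has Hausdorff dimension zero.
\end{thm}

The earlier results exclude frequencies from particular intervals. Frequencies below $2$ were classified in \cite{ACS,CSS}. The values $2m$ and $2m+2s$ are isolated \cite{CSV,SY,Car,CC}. There are no frequencies in $(2m,2m+2s)$ \cite{FSa1,CC} nor, for $s<1/2$, in $(m+2s,m+1)$ \cite{CC}. These results do not prevent $\mathcal{A}_{n,s}$ from filling a subinterval of $(2m+1,2m+1+2s)$, $m\geq1$. An explicit list is not to be expected: for $s=1/2$, Franceschini and Savin \cite{FSa2} found frequencies for $n=2$ that do not occur for $n=1$.

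Frequencies are critical values of a Rayleigh quotient, so Theorem \ref{thm:freq} is a Sard theorem. The difficulty is that the constraint makes the reduced energy only $C^{1,1}$, while Sard's theorem needs many derivatives. We replace derivatives by the following structure theorem.

A semialgebraic set has \emph{complexity} at most $d$ if it is defined by at most $d$ polynomial inequalities, of degree at most $d$, in at most $d$ variables. A \emph{patch} of complexity $d$ in a Hilbert space is such a set inside a linear subspace of dimension at most $d$. For a ball $B$, the norm of $H^{-d}(B)$ is computed after rescaling $B$ to $B_1$.

\begin{thm}[Semialgebraic approximation]\label{thm:tame}
Let $n\geq1$ and $0<s<1/2$. For all $\eta,\tau>0$ there is $d$ with the following property. For every small $\eps$ there is a set $Z\subset H^{-d}(B_{\eps^\tau})$, which is a union of at most $\eps^{-\eta}$ patches of complexity $d$, such that
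\begin{enumerate}[$(1)$]
\item every solution in $B_1$ with $|u|\leq1$ is within $\eps^{1-\eta}$ of $Z$;
\item every point of $Z$ is within $\eps^{1-\eta}$ of a solution in $B_{\eps^\tau}$ bounded by $\eps^{-d}$.
\end{enumerate}
\end{thm}

The small ball only serves to discard high order modes, and $\tau$ is arbitrarily small. On differences of solutions the weak norm controls the interior supremum with an arbitrarily small loss, see Lemma \ref{lem:weak}. Theorem \ref{thm:tame} says that the set of solutions has the semialgebraic complexity of a $C^\infty$ object, in the sense of Yomdin \cite{Y2}, however degenerate the free boundaries are.

Here is a second application. Recall from \cite{CSS} that, for a smooth obstacle $\varphi$, a free boundary point $x_0$ of the extended solution $U$ is either \emph{regular}, of order $1+s$, or \emph{degenerate}, in which case $|U(X)-\varphi(x)|\leq C|X-x_0|^2$. Near regular points the free boundary is $C^\infty$ \cite{JN,KRS}.

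\begin{thm}[Monotone families]\label{thm:times}
Let $n\geq1$, $0<s<1/2$ and $\varphi\in C^\infty(\R^n)$. Let $U_t$, $0\leq t\leq1$, be uniformly bounded even solutions in $B_1$ of the thin obstacle problem for $\LL$ with obstacle $\varphi$. Assume that for $t'>t$ we have $U_{t'}\geq U_t$, and $U_{t'}(X_0)-U_t(X_0)\geq t'-t$ at a fixed point $X_0\notin\{y=0\}$. Then the set of $t$ for which $U_t$ has a degenerate free boundary point has Hausdorff dimension zero.
\end{thm}

This set was shown to have measure zero for $n=1$ in \cite{FR}, and for $n\leq3$ in \cite{FT} ($s=1/2$) and \cite{CC} (all $s$). For the classical obstacle problem see \cite{FRS} in dimensions up to four, and the preprints \cite{Kim,Six} in dimensions five and six.

We do not prove that $\mathcal{A}_{n,s}$ is discrete, and we do not treat $s\geq1/2$. The assumption $s<1/2$ enters in two ways. It gives the spectral gaps behind Lemma \ref{lem:three}. It also makes the capacity of a neighborhood of the free boundary polynomially small, which gives Lemma \ref{lem:lin}. For $s>1/2$ the linearized problem can itself be an obstacle problem \cite{FJ}.

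Several ideas come from other places. Deducing Sard theorems and entropy bounds from semialgebraic approximation is due to Yomdin \cite{Y1,Y2}, see also \cite{Gr,LRT}. In those works the approximation comes from smoothness or is assumed. Lemma \ref{lem:three} extends the gaps of \cite{CC} from homogeneous solutions to arbitrary differences, by weighted positivity in the spirit of \cite{Ei} and a Carleman argument as in \cite{Ru}. Lemma \ref{lem:finite} is a counting argument of the type in \cite{CM}, and Lemma \ref{lem:split} is a polynomial form of cone splitting \cite{CN}.

Section \ref{sec:2} contains the estimates for differences of solutions and Section \ref{sec:3} the semialgebraic tools. In Section \ref{sec:4} we approximate all the solutions that stay close to one model through a long range of scales. Section \ref{sec:5} shows that few models are needed. Theorem \ref{thm:tame} is proved by induction in Section \ref{sec:6}, and the other two theorems in Section \ref{sec:7}.

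\smallskip

\noindent\textbf{Notation.} From now on $0<s<1/2$. We identify $\R^n$ with $\{y=0\}$. Balls are taken in $\R^{n+1}$, and a ball is \emph{thin} if its center is in $\R^n$. All functions are even in $y$, so a ball stands for itself together with its mirror image. Spaces $L^2$ and $H^1$ carry the weight $|y|^a$. We write $\|w\|_B$ for the weighted $L^2$ average of $w$ on $B$, and $\|w\|_{x,r}$, $\|w\|_r$ when $B=B_r(x)$, $B_r$. The rescaled norm of the unweighted space $H^{-M}(B)$ is $[w]_B$. We call $M$ the \emph{order}. It may be increased finitely many times during a proof. ``Bounded'' always means bounded independently of $\eps$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Three balls inequality, weak norms and linearization}\label{sec:2}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We use the following facts, see \cite{CSS,FS}. Solutions are the local minimizers of $\int|y|^a|\nabla u|^2$ among functions that are nonnegative on $\R^n$. If $u$ is a solution in $B_2$ with $|u|\leq1$, then $u$, $\nabla_xu$ and $y^au_y$ are bounded in $C^{\alpha_0}(\overline{B_1}\cap\{y\geq0\})$ for some $\alpha_0>0$. We put $\mu_u:=-\lim_{y\to0^+}y^au_y\geq0$. Almgren's frequency $r\int_{B_r}|y|^a|\nabla u|^2/\int_{\partial B_r}|y|^au^2$, centered at any point of $\R^n$, is nondecreasing in $r$, and it is constant only when $u$ is homogeneous. We also use the linear theory for $A_2$ weights of \cite{FKS}.

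Let $\D(B)$ be the class of $w\in H^1_{\rm loc}(B)$ such that $\LL w=0$ outside $\R^n$ and both $w_+$ and $w_-$ are subsolutions. These functions satisfy the Caccioppoli inequality, the local supremum bound and the maximum principle. Also $\langle\LL w,\zeta w\rangle\geq0$ for cutoffs $\zeta\geq0$. Differences of solutions belong to $\D$. By taking difference quotients, so do $\partial_eu$ for $e\in\R^n$ and $X\cdot\nabla u-\lambda u$.

For a closed set $\Lambda\subset\R^n$, let $\H_\Lambda(B)$ be the space of $\ell\in L^2(B)\cap H^1_{\rm loc}(B)$ whose trace vanishes almost everywhere on $\Lambda$, and which satisfy $\LL\ell=0$ against compactly supported test functions with the same property. It is a closed subspace of $L^2(B)$, contained in $\D(B)$.

\subsection{Three balls inequality}

Set $\nu_m:=m+s+\frac12$. This is the midpoint of $(m+2s,m+1)$.

\begin{lem}\label{lem:three}
For each integer $m\geq0$ there are $C,\gamma>0$ such that, for $w\in\D(B_R)$ and $r\leq\rho\leq R$,
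$$\|w\|_\rho\leq C(\rho/r)^{\nu_m-\gamma}\|w\|_r+C(\rho/R)^{\nu_m+\gamma}\|w\|_R.$$
\end{lem}

\begin{proof}
Write $\nu=\nu_m$, $X=e^t\theta$ and $W=e^{-\nu t}w$. On the cylinder $\R\times S^n$ with weight $|\theta_{n+1}|^a$, the operator $-\LL$ becomes, up to a positive factor,
$$P=-(\partial_t+\nu)^2-(n-2s)(\partial_t+\nu)-\Delta_a.$$
On even functions the spherical part $-\Delta_a$ has eigenvalues $k(k+n-2s)$, $k=0,1,\ldots$ So the symbol of $P$ is $(k-\lambda)(k+\lambda+n-2s)$, with $\lambda=\nu+i\xi$. Since $\nu$ is not an integer, $P:H^1\to H^{-1}$ is invertible.

The trace maps $H^1$ onto $H^s(\R\times S^{n-1})$. On spherical harmonics of degree $j$, the symbol of $\tr P^{-1}\tr^*$ is a fixed positive multiple of $1/M_j(\lambda)$, where
$$M_j(\lambda)=g(z_1)g(z_2),\quad g(z)=\frac{\Gamma(z+s)}{\Gamma(z)},\quad z_1=\frac{j-\lambda}{2},\quad z_2=\frac{j+\lambda+n}{2}-s.$$
For $2s-n<\operatorname{Re}\lambda<0$ this is the classical formula $(-\Delta)^s(|x|^\lambda Y_j)=4^sM_j(\lambda)|x|^{\lambda-2s}Y_j$. It extends by meromorphic continuation. On our line, $|M_j(\lambda)|$ is comparable to $(1+j+|\xi|)^{2s}$.

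By the product formula for $\Gamma$, the argument of $g(z)$ has the sign of $\operatorname{Im}z$, and its modulus is the angle under which $E=\bigcup_{k\geq0}[-k-s,-k]$ is seen from $z$. We have $\operatorname{Re}z_1\in-\frac s2+\frac14+\frac12\mathbb{Z}$. Hence $E$ and its reflection about $\operatorname{Re}z_1$ are disjoint, and both miss the open intervals of length $\frac12-s$ centered at $\operatorname{Re}z_1+\frac12\mathbb{Z}$. So $|\arg g(z_1)|\leq\pi/2-c$. Since $\operatorname{Re}z_2>1/2$, the set $E+\frac12$ lies to the left of $z_2$, is disjoint from $E$ and is seen under a larger angle. So $|\arg g(z_2)|\leq\pi/4$. The two arguments have opposite signs. Therefore
\begin{equation}\label{positive}
\operatorname{Re}\big(1/M_j(\lambda)\big)\geq c(1+j+|\xi|)^{-2s}.
\end{equation}

For real $\zeta=\zeta(t)\in C_c^\infty$ we have $P(\zeta W)=\tr^*f+F$, with $F=[P,\zeta]W$ and $f\in H^{-s}$. By the sign condition in $\D$ and \eqref{positive},
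$$0\geq\langle f,\tr(\zeta W)\rangle\geq c\|f\|_{H^{-s}}^2-C\|f\|_{H^{-s}}\|F\|_{H^{-1}}.$$
Thus $\|\zeta W\|_{L^2}\leq C\|F\|_{H^{-1}}\leq C\|(|\zeta'|+|\zeta''|)W\|_{L^2}$. We may assume that $\rho\leq R/8$. Take $\zeta=\chi(t)/\cosh(\gamma(t-\log\rho))$, where $\chi$ cuts off in $B_r\setminus B_{r/2}$ and in $B_R\setminus B_{R/2}$. For small $\gamma$ the terms with no derivative on $\chi$ are absorbed. This bounds $w$ in $B_{4\rho}\setminus B_\rho$, and then in $B_\rho$ by the maximum principle.
\end{proof}

Fix an integer $m_*$, a number $\gamma\leq\frac12-s$ that works for all $m\leq m_*$, and then a large constant $K$. We say that $w$ is \emph{$m$-fast} at $(x,r)$ if $\|w\|_{x,Kr}>K^{\nu_m}\|w\|_{x,r}$, and \emph{$m$-slow} otherwise.

\begin{cor}\label{cor:fast}
Let $w\in\D$ and $0\leq m\leq m_*$. The following hold for thin balls in the domain of $w$.
\begin{enumerate}[$(1)$]
\item If $w$ is $m$-fast at $(x,r)$, then $\|w\|_{x,t'}\geq c(t'/t)^{\nu_m+\gamma}\|w\|_{x,t}$ for $r\leq t\leq t'$.
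\item If $w$ is $m$-fast at $(x,r)$, $R\geq Kr$ and $|x'-x|\leq R$, then $\|w\|_{x',KR}\geq4K^{\nu_m}\|w\|_{x',R}$, and $w$ is $m$-fast at $(x',R)$.
\item If $w$ is $m$-slow at $(x,R)$, then $\|w\|_{x,t'}\leq C(t'/t)^{\nu_m}\|w\|_{x,t}$ for $t\leq t'\leq KR$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $a_t=t^{-\nu_m}\|w\|_{x,t}$ and assume $a_r<a_{Kr}$. For large $K$, Lemma \ref{lem:three} with radii $r,Kr,t'$ gives $a_r\leq2C(Kr/t')^\gamma a_{t'}$. Using it again with radii $r,t,t'$ we get (1), with a constant independent of $K$ when $t\geq Kr$. The choice $t=2R$, $t'=KR/2$ gives (2). By (2), slowness at $R$ passes to all radii $R/K^i$, which gives (3).
\end{proof}

A nonzero solution is \emph{admissible} in a thin ball $B$ if it is $m_*$-slow at every $(x,r)$ with $B_{Kr}(x)\subset B$. It is then \emph{doubling} in $B$: for a fixed constant $\Theta$,
$$\|u\|_{x,R}\leq\Theta(R/r)^\Theta\|u\|_{x,r},\quad\hbox{whenever}~x\in\R^n,~r\leq R,~B_R(x)\subset B.$$
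Constants may depend on $n$, $s$, $m_*$ and $\Theta$.

\begin{lem}[Finite dimensionality]\label{lem:finite}
For every $k$ there are $C,D$ such that, for every closed $\Lambda$ and $r\leq1/2$, there is a subspace $Y\subset\H_\Lambda(B_1)$, with $\dim Y\leq D$, whose orthogonal projection satisfies $\sup_{B_r}|\ell-\pi_Y\ell|\leq Cr^k\|\ell\|_1$.
\end{lem}

\begin{proof}
We may take $r$ small. Let $Y^\perp$ consist of the $\ell$ with zero weighted mean on each cube meeting $B_{2r}$ of a grid of side $hr$. The Poincar\'e and Caccioppoli inequalities give $\|\ell\|_{2r}\leq Ch\|\ell\|_{8r}$. Choose $m$ with $\nu_m>k$. For small $h$, either $\ell=0$ in $B_{2r}$ or $\ell$ is $m$-fast at $(0,2r)$. Apply Corollary \ref{cor:fast}(1), with $m$ in place of $m_*$.
\end{proof}

\subsection{Weak norms}

For a bounded operator $A$ between Hilbert spaces and $\kappa>0$, let $A^\kappa:=(A^*A+\kappa^2)^{-1}A^*$. By the spectral theorem, with $w'=w-A^\kappa Aw$,
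\begin{equation}\label{tikhonov}
\|A^\kappa\|\leq1/\kappa,\qquad\|AA^\kappa\|\leq1,\qquad\|w'\|\leq\|w\|,\qquad\|Aw'\|\leq\kappa\|w\|.
\end{equation}

\begin{lem}\label{lem:weak}
Fix any order $M$ and $\theta,\sigma\in(0,1)$. Let $B$ be any ball.
\begin{enumerate}[$(1)$]
\item If $w\in\D(B)$, then $\sup_{\frac12B}|w|\leq C[w]_B^{1-\theta}\|w\|_B^\theta$.
\item For small $\eps$ and every closed $\Lambda$ there is a linear map $\Xi:H^{-M}(B)\to\H_\Lambda(B)$, of norm at most $\eps^{-3}$, such that
$$\sup_{\frac12B}|\Xi g|\leq\eps^{-\sigma}[g]_B,\qquad\sup_{\frac12B}|\Xi\ell-\ell|\leq\eps^2\|\ell\|_B\quad\hbox{for}~\ell\in\H_\Lambda(B).$$
\end{enumerate}
\end{lem}

\begin{proof}
Let $B$ have radius one. The subsolution $|w|$ is locally bounded by its $L^1$ norm. Mollifying at scale $h$ and using the Caccioppoli inequality, we get $\sup_{B'}|w|\leq Ch^{-M-n-1}[w]_B+Ch\|w\|_{B''}$ for concentric balls $B'\Subset B''\subset B$. Optimizing in $h$ gives an interpolation inequality with some fixed exponent. Iterating it over enough nested balls gives (1). For (2) take $\Xi=A^\kappa$, where $A$ is the inclusion of $\H_\Lambda(B)$ in $H^{-M}(B)$ and $\kappa=\eps^3$, and combine \eqref{tikhonov} with (1).
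\end{proof}

We will use (1) for functions bounded by a power of $1/\eps$. It then turns a bound $[w]_B\leq E$, with $E\geq\eps$, into $\sup_{\frac12B}|w|\leq\eps^{-\sigma}E$, for any $\sigma>0$ and any order.

\subsection{Linearization}

\begin{lem}\label{lem:lin}
There is $c_0>0$ with the following property. Let $B$ be a thin ball and let $u_*$ be a solution that is doubling in $4B$. Let $u,v$ be solutions in $2B$ that differ from $u_*$ there by at most $\kappa\|u_*\|_B$, and put $S=\sup_{2B}|u-v|$. Then there is $\ell\in\H_{\Lambda(u_*)}(B)$ with $|\ell|\leq S$ and
$$\|u-v-\ell\|_B\leq C\kappa^{c_0}S.$$
\end{lem}

\begin{proof}
Let $B=B_1$, $\|u_*\|_1=1$ and $\kappa$ be small. For a doubling solution, the set $\{u_*=\mu_{u_*}=0\}\subset\R^n$ has dimension at most $n-1$. This follows from Federer's dimension reduction, because the set is empty for the solutions $1$ and $-|y|^{2s}$ that do not depend on $x$. See \cite{FS} for much more. As $n-2s>n-1$, its part in $\overline{B_1}$ is covered by finitely many thin balls with $r_i\leq1/2$ and $\sum r_i^{n-2s}\leq1/2$. By compactness of normalized doubling solutions, we may assume that $r_i\geq c$ and that $u_*+\mu_{u_*}\geq c$ in the rest of $\overline{B_1}\cap\R^n$.

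Repeat this in each ball, for $c\log(1/\kappa)$ generations. By doubling, for any fixed $c'>0$ the set $A=\{u_*+\mu_{u_*}\leq\kappa^{c'}\}\cap\overline{B_1}$ is then covered by balls with $\sum r_i^{n-2s}\leq C\kappa^{2c_0}$. The capacity of a thin ball is comparable to $r^{n-2s}$. So there is $0\leq\chi\leq1$, equal to $1$ on these balls, with $\|\chi\|_{H^1}\leq C\kappa^{c_0}$.

By interpolation, $\mu_u$ and $\mu_v$ are within $C\kappa^{2c'}$ of $\mu_{u_*}$ if $c'$ is small. So near a point of $\R^n\setminus A$ the three solutions are all positive, or they all vanish on $\R^n$. Thus $w=u-v$ solves the linear problem for $\Lambda(u_*)$ outside $A$. Let $\ell\in\H_{\Lambda(u_*)}(B_1)$ have the boundary values of $(1-\chi)w$. Let $h$ minimize the energy among functions equal to $\chi$ on $\partial B_1$ and on the balls. The maximum principle gives $|\ell|\leq S$ and $|w-\ell|\leq2Sh$. Finally, $\|h\|_1\leq C\|\chi\|_{H^1}$.
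\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Simple functions and tame families}\label{sec:3}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We use the standard uniform bounds of semialgebraic geometry \cite{BCR}. First order definitions and semialgebraic choices preserve bounded complexity. A set of bounded complexity has boundedly many components, and two points of a component are joined in it by a path of bounded complexity. A function of one variable of bounded complexity is smooth and monotone between boundedly many points.

\subsection{Simple functions}

The next lemma combines the vertical decomposition of \cite{CEGS} with the reparametrization of \cite{Y1,Gr}. What matters is that $A$ does not depend on the complexity or on the precision.

\begin{lem}\label{lem:cells}
For each $p$ there is $A=A(p)$ with the following property. Let $\sigma,k>0$ and consider $O(\eps^{-\sigma})$ functions $f_i:[-1,1]^p\to[-1,1]$ of bounded complexity.
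\begin{enumerate}[$(1)$]
\item The cube splits into $O(\eps^{-A\sigma})$ cells of bounded complexity. On each cell every $f_i$ has constant sign, and is within $\eps^k$ of a linear combination, with bounded coefficients, of boundedly many bounded functions of bounded complexity that depend only on the cell.
\item The integral of $f_i$ in the last variable is within $\eps^k$ of a sum of $O(\eps^{-A\sigma})$ bounded functions of bounded complexity.
\end{enumerate}
\end{lem}

\begin{proof}
We use induction on $p$. Write $t=(t',t_p)$, add $t_p$ to the collection and take an integer $q>(k+1)/\sigma$. Fix $t'$. Each pair of functions gives boundedly many cut points in $t_p$, between which both are smooth, and the signs of $f_i$, of $|\partial_pf_i|-|\partial_pf_{i'}|$ and, where defined, of $d^lf_i/df_{i'}^l$, $l\leq q+1$, are constant.

Between consecutive cuts use as coordinate $\theta$ a function with largest $|\partial_pf_i|$. Every $f_i$ is $1$-Lipschitz in $\theta$. Its derivatives up to order $q$ are monotone, so $|d^lf_i/d\theta^l|\leq C\delta^{-l}$, where $\delta$ is the distance to the ends of the interval. Cut off two end pieces of length $\eps^{k+1}$, on which we approximate by constants. Divide the rest into $O(\eps^{-2\sigma})$ pieces of length at most $\eps^\sigma\delta$, on which we use Taylor polynomials of degree $q-1$ in the normalized coordinate.

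Each end point and each Taylor coefficient is determined by an absolute number of the $f_i$ and the label of the piece. So they are found among $O(\eps^{-C\sigma})$ bounded functions of $t'$ of bounded complexity, with $C$ absolute. Apply the inductive hypothesis to these functions, to the differences of end points and to the signs that select $\theta$. Over each resulting cell the subdivision has a fixed pattern. Its bands and graphs are the cells in (1). For (2), subdivide in the same way for the single function $f_i$, with $\theta=t_p$. Discard the end pieces and integrate the polynomials.
\end{proof}

A function from $[-1,1]^p$ to a Banach space is \emph{$\sigma$-simple} if it is a sum of $O(\eps^{-\sigma})$ terms $f_ie_i$, with $f_i$ as in Lemma \ref{lem:cells} and vectors $e_i$ bounded by a fixed power of $1/\eps$.

\begin{rem}[Operations]\label{rem:op}
Each of the following can be done with an error $\eps^k$, for any prescribed $k$, and multiplies $\sigma$ by a constant that depends \emph{only on the number of variables}.
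\begin{enumerate}[(a)]
\item Adding $O(\eps^{-\sigma})$ simple functions, applying an operator valued simple function to a simple function, and integrating in some of the variables.
\item Splitting the cube into cells on which a simple function has bounded complexity and takes values in a subspace of bounded dimension. For Hilbert valued functions, the image of each cell is a patch.
\item Replacing a Hilbert valued simple function by a nearest point in a union of $O(\eps^{-\sigma})$ closed patches. For each cell in (b) and each patch, the distance and a nearest point have bounded complexity. Then apply Lemma \ref{lem:cells} to the differences of the distances.
\item Writing the set of $t$ such that $\|f(t,\xi)\|\leq E$ for all $\xi$, for $O(\eps^{-\sigma})$ Hilbert valued simple functions $f$, as a union of cells. By (b) its complement is a union of sets of bounded complexity. Apply Lemma \ref{lem:cells} to their indicator functions.
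\item Replacing by a simple function a function of $\xi$ whose derivatives of order $q$ are bounded by $C_q\eps^{-k'}(\eps^\sigma(|\xi|+r))^{-q}$, where $r\geq\eps^{k'}$ and $k'$ is fixed. Use Taylor polynomials on cubes of side $\eps^{2\sigma}(|\xi|+r)$.
\end{enumerate}
Only finitely many derivatives are used in (e). So (e) applies to translations and rotations of distributions, once we increase the order $M$ in the target.
\end{rem}

\begin{lem}[Covering]\label{lem:cover}
Let $Z$ be a patch of bounded complexity and diameter, let $P$ be a linear map of bounded norm into a Hilbert space, and let $r,\kappa,\rho\in(0,1)$. Let $Z'$ be the set of $\zeta\in Z$ such that $\{P(\zeta'-\zeta):\zeta'\in Z,~|\zeta'-\zeta|\leq r\}$ lies within $\kappa r$ of a subspace of dimension at most $D$. Then $P(Z')$ is covered by $C\rho^{-D}$ sets of diameter $C(\rho+\kappa)$.
\end{lem}

\begin{proof}
We may work in spaces of bounded dimension. There every subspace is a graph of bounded slope over a coordinate subspace. So $Z'$ is covered by boundedly many sets
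$$Z_\pi=\{\zeta\in Z:|P(\zeta'-\zeta)|\leq C|\pi P(\zeta'-\zeta)|+C\kappa r~\hbox{for all}~\zeta'\in Z,~|\zeta'-\zeta|\leq r\},$$
where $\pi$ is a coordinate projection of rank at most $D$. They have bounded complexity. Split $Z_\pi$ according to the cube of side $\rho$ that contains $\pi P\zeta$, and then into components. Two points of a component are joined by a path along which each coordinate has boundedly many intervals of monotonicity. The path has bounded length, and its image under $\pi P$ has length at most $C\rho$. Add the defining inequality over $C/r$ steps along it.
\end{proof}

\subsection{Tame families}

\begin{defn}
A \emph{family} assigns to each $\eps$ a set of pairs $(u,B)$, where $B$ is a thin ball and $u$ is a solution in $B$, with a common bound for $|u|$. We rescale each $B$ to $B_1$ without changing the values of $u$. The family is \emph{tame} if Theorem \ref{thm:tame} holds with (1) required only for its members.
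\end{defn}

\begin{rem}\label{rem:tame}
Subfamilies and finite unions of tame families are tame. We also have the following.
\begin{enumerate}[(a)]
\item Suppose that for each $\eps$ we have a collection of sets of pairs, and that every way of choosing one set for each $\eps$ gives a tame family. Then, for given $\eta,\tau$, one $d$ works for all these sets when $\eps$ is small. Otherwise we could choose sets along which the least possible $d$ is unbounded.
\item Tameness is preserved if we add bounded nonnegative multiples of the members, or their rotations in $x$, by Remark \ref{rem:op}(e).
\item A family is tame if, for every $\tau_0>0$, the pairs $(u,\eps^{\tau_0}B)$ form a tame family. Take $\tau_0=\tau/2$.
\item Solutions that are within $C\eps$ of a nonnegative constant form a tame family. With $k_0:=1/\alpha_0$, this applies to thin balls in $\frac12B$ whose radius is at most $C\eps^{k_0}$ times that of $B$.
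\end{enumerate}
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Solutions close to one model}\label{sec:4}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $V\subset\R^n$ be a subspace of dimension $j\leq n-1$. Write $X=(\xi,z)$, with $\xi\in V$ and $z\in V^\perp\subset\R^{n+1}$.

\begin{prop}[Gluing]\label{prop:glue}
Fix $\delta,k>0$. For each $\eps$ let $\eps^k\leq\rho\leq1$, let $u_*$ be a bounded solution that is independent of $\xi$ and doubling in $B_4$, and let $\mathcal{U}$ be a set of solutions in $B_2$ with
\begin{equation}\label{close}
|u(X)-u_*(X)|\leq\eps^\delta\|u_*\|_{|z|+\rho},\quad X\in B_2.
\end{equation}
Assume that, for every $\sigma>0$, the pairs $(u,B_r(x))$ with $u\in\mathcal{U}$, $B_r(x)\subset B_2$ and
\begin{equation}\label{side}
r\leq\eps^\sigma(\dist(x,V)+\rho)
\end{equation}
form a tame family. Then the pairs $(u,B_1(p))$, with $u\in\mathcal{U}$, $p\in\R^n\cap V^\perp$ and $|p|\leq1$, form a tame family.

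If $V=\{0\}$, $p=0$, $\rho=\eps$ and $\tau<1$, the solutions $v$ in Theorem \ref{thm:tame}$(2)$ can be taken with $|v(X)|\leq\eps^{-\eta}(\|u_*\|_{|X|+\eps}+\eps)$.
\end{prop}

We call the balls in \eqref{side} \emph{side balls}. The proof is a Newton scheme with a bounded number of steps, in which the linear problem is frozen at the model $u_*$. Nothing is assumed about the shape of $\Lambda(u_*)$.

Fix $\eta,\tau$. We will choose $\sigma>0$ last. Constants $C$ in exponents may depend on $\delta$ and $\tau$, but not on $\sigma$. If $|p|+\rho\geq\eps^{\tau-2\sigma}$, then $B_{\eps^{\tau-\sigma}}(p)$ is a side ball, and the hypothesis already provides $Z$. So we assume that $|p|+\rho\leq\eps^{\tau-2\sigma}$.

\subsection{The covering and the linear problem}

Let $r(z)=\frac12\eps^{2\sigma}(|z|+\rho)$. Take a Whitney covering of $\{|z|\leq1\}\subset V^\perp$ with centers $z_Q$ and radii $10^{-4}r(z_Q)$. It has $O(\eps^{-C\sigma})$ balls. We use indices $\alpha=(Q,\xi)$, $\xi\in V$, and set
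$$X_\alpha=(\xi,z_Q),\quad r_\alpha=r(z_Q),\quad B'_\alpha=B_{10^{-4}r_\alpha}(X_\alpha),\quad H_\alpha=\|u_*\|_{|z_Q|+\rho}.$$
Integration in $d\alpha$ means summing in $Q$ and integrating in $r_\alpha^{-j}d\xi$. Choose smooth $\chi_\alpha\geq0$ supported in $B'_\alpha$, with $\int\chi_\alpha\,d\alpha=1$. For fixed $Q$ they are translates of each other.

If $X_\alpha$ is within $r_\alpha/8$ of $\R^n$, let $B_\alpha$ be the thin ball of radius $r_\alpha$ centered at its projection. Otherwise let $B_\alpha=B_{r_\alpha/16}(X_\alpha)$. We write $\alpha\sim\beta$ if $B'_\alpha$ meets $B'_\beta$. In that case $2B'_\alpha\subset\frac14B_\beta$. If $B_\alpha$ is thin, then $\eps^{-\sigma}B_\alpha$ is a side ball. So the hypothesis, with $\eta=\tau=\sigma$, gives one union $Z_0$ of at most $\eps^{-\sigma}$ patches that serves for all thin $B_\alpha$.

Let $\Lambda$ be the contact set of $u_*$ in $\{|z|\leq2\}$, extended along $V$. For bounded $m$ on $B'_\alpha$, let $G_\alpha m$ be the finite energy solution in $\R^{n+1}$, vanishing on $\Lambda$ and at infinity, of
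$$\LL w=[\LL,\chi_\alpha]m=2\dive(|y|^am\nabla\chi_\alpha)-m\LL\chi_\alpha.$$
As before, test functions vanish on $\Lambda$. Apply De Giorgi's estimate in a thin ball of radius comparable to $\eps^{-2\sigma}r_\alpha$ that contains $B'_\alpha$. Outside it compare with the fundamental solution, which has degree $2s-n$. We get
$$|G_\alpha m(X)|\leq\eps^{-C\sigma}(1+|X-X_\alpha|/r_\alpha)^{2s-n}\sup|m|.$$
Since $n-2s>j$, it follows that
\begin{equation}\label{green}
\int|G_\alpha m_\alpha|\,d\alpha\leq\eps^{-C\sigma}\sup_\alpha\sup|m_\alpha|.
\end{equation}
The same holds with $\Lambda=\emptyset$.

Consider $m\mapsto G_\alpha m|_{B_\beta}$ as an operator into $H^{-M}(B_\beta)$. For fixed Whitney balls it depends only on $\xi=\xi_\beta-\xi_\alpha$. Its derivatives of order $q<M$ are bounded by
\begin{equation}\label{kernel}
C_q\eps^{-C\sigma}(|\xi|+r_\alpha+r_\beta)^{-q}.
\end{equation}
Indeed, if $|X_\alpha-X_\beta|\leq10(r_\alpha+r_\beta)$, the radii are comparable and the derivatives fall on the test function. Otherwise $G_\alpha m\in\H_\Lambda$ in a ball of radius $|X_\alpha-X_\beta|/2$ around $X_\beta$. As $\Lambda$ is invariant along $V$, its $\xi$-derivatives are also in $\H_\Lambda$, and we iterate the Caccioppoli inequality.

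\subsection{The iteration}

Let $J=\lceil1/(c_0\delta)\rceil$ and $R_i=\frac12\eps^{i\tau/(2J)}$. Let $E_0$ be a large constant and $E_{i+1}=\eps^{-C\sigma}(\eps^{c_0\delta}E_i+\eps)$. Then $E_J\leq\eps^{1-C\sigma}$.

\begin{lem}\label{lem:newton}
There is $D$, independent of $\sigma$, such that for $0\leq i\leq J$ the following holds. There are $g_\alpha(t)\in H^{-M}(B_\alpha)$, defined for $t\in[-1,1]^{iD}$ and $X_\alpha\in B_{R_i}$, which are $C\sigma$-simple in $(t,\xi)$ for each $Q$. For every $u\in\mathcal{U}$ there is $t$ with $[u-g_\alpha(t)]_{B_\alpha}\leq E_i$ for all these $\alpha$.
\end{lem}

\begin{proof}
For $i=0$ take $g_\alpha=0$. Suppose that the $g_\alpha$ are given at step $i$. We first replace them by local solutions. If $B_\alpha$ is thin, let $\hat v_\alpha(t)$ be a point nearest to $g_\alpha(t)$ in
$$\{\zeta\in\overline{Z_0}:[\zeta-u_*]_{B_\alpha}\leq C\eps^\delta H_\alpha+\eps^{1-\sigma}\},$$
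and let $v_\alpha(t)$ be a solution within $2\eps^{1-\sigma}$ of it. If $B_\alpha$ is not thin, let $\hat v_\alpha=v_\alpha=\Xi g_\alpha$, with $\Xi$ as in Lemma \ref{lem:weak}. In both cases $\hat v_\alpha$ is simple.

Now let $t$ correspond to $u$. By \eqref{close}, the set above contains a point within $\eps^{1-\sigma}$ of $u$. So Lemma \ref{lem:weak} gives
\begin{equation}\label{local}
\sup_{\frac12B_\alpha}|u-v_\alpha|\leq\eps^{-C\sigma}E_i.
\end{equation}
We claim that there is $\ell_\alpha\in\H_\Lambda(\frac14B_\alpha)$ with
\begin{equation}\label{linear}
|\ell_\alpha|\leq\eps^{-C\sigma}E_i,\qquad\|u-v_\alpha-\ell_\alpha\|_{\frac14B_\alpha}\leq E':=\eps^{-C\sigma}(\eps^{c_0\delta}E_i+\eps).
\end{equation}
If $B_\alpha$ is not thin, take $\ell_\alpha=u-v_\alpha$. If it is thin, both $u$ and $v_\alpha$ are within $\eps^{-C\sigma}(\eps^\delta H_\alpha+\eps)$ of $u_*$ in $\frac12B_\alpha$. When $\eps^\delta H_\alpha\leq\eps$ take $\ell_\alpha=0$. Otherwise, doubling gives $\|u_*\|_{\frac14B_\alpha}\geq\eps^{C\sigma}H_\alpha$, and Lemma \ref{lem:lin} applies with $\kappa=\eps^{\delta-C\sigma}$. The functions $v_\alpha$ and $\ell_\alpha$ only have to satisfy inequalities with room to spare in separable spaces, so they can be chosen measurably in $\xi$.

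Let $\bar\ell=\int\chi_\alpha\ell_\alpha\,d\alpha$. In $B_{R_i/2}$ we have $\int[\LL,\chi_\alpha]\,d\alpha=0$. So, against test functions that vanish on $\Lambda$,
$$\LL\bar\ell=\int[\LL,\chi_\alpha]m_\alpha\,d\alpha,\qquad m_\alpha:=\ell_\alpha-\bar\ell=\int_{\beta\sim\alpha}\chi_\beta(\ell_\alpha-\ell_\beta)\,d\beta\quad\hbox{in}~B'_\alpha.$$
Let $\Xi_\alpha$ be the map of Lemma \ref{lem:weak} for $\Lambda$ and $2B'_\alpha$. For fixed $Q$ these maps are translates of each other. Define, for all $t$,
$$\hat m_\alpha:=\int_{\beta\sim\alpha}\chi_\beta\,\Xi_\alpha(\hat v_\beta-\hat v_\alpha)\,d\beta.$$
By \eqref{linear}, $|m_\alpha-\hat m_\alpha|\leq\eps^{-C\sigma}E'$ in $B'_\alpha$. Integrating over $X_\alpha\in B_{R_i/2}$, we have
$$\ell_0:=\bar\ell-\int G_\alpha m_\alpha\,d\alpha\in\H_\Lambda(B_{R_i/4}),\qquad|\ell_0|\leq\eps^{-1}.$$
By Lemma \ref{lem:finite}, $\ell_0$ is within $\eps$ in $B_{2R_{i+1}}$ of an element of a fixed subspace $Y\subset\H_\Lambda(B_{R_i/4})$ of dimension at most $D=D(\tau,J)$. Parametrize a cube of $Y$ containing its ball of radius $\eps^{-1}$ linearly, as $\ell(t')$, $t'\in[-1,1]^D$. The new approximations are the restrictions to the balls $B_\beta$, $X_\beta\in B_{R_{i+1}}$, of
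$$\int\chi_\alpha\hat v_\alpha(t)\,d\alpha+\int G_\alpha\hat m_\alpha(t)\,d\alpha+\ell(t').$$
By \eqref{linear} and \eqref{green}, for the right $t'$ the error is at most $\eps^{-C\sigma}E'=E_{i+1}$.

It remains to check that they are simple. The operators that compare balls with $\alpha\sim\beta$, or that restrict $\chi_\alpha\hat v_\alpha$ to a ball $B_\beta$ meeting $B'_\alpha$, are smooth in the relative translation at scale $r_\alpha$, after increasing the order. The operators $G_\alpha$ satisfy \eqref{kernel}. The elements of $Y$ are smooth in $\xi$ at scale $R_i$. So we have applied a fixed number of the operations in Remark \ref{rem:op}, in at most $JD+2n$ variables.
\end{proof}

\subsection{Proof of Proposition \ref{prop:glue}}

Form $\hat v_\alpha$ and $v_\alpha$ once more at step $J$. Let $S$ be the set of $t$ such that, for all $\alpha\sim\beta$ with centers in $B_{R_J}$,
$$[\hat v_\alpha-\hat v_\beta]_{2B'_\alpha}\leq\eps^{1-C\sigma},\qquad[\hat v_\alpha-u_*]_{2B'_\alpha}\leq H_\alpha+\eps^{1-C\sigma}.$$
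By \eqref{local}, $S$ contains the parameter of every $u\in\mathcal{U}$. By Remark \ref{rem:op}(d), it is a union of $O(\eps^{-C\sigma})$ cells. Let $Z$ be the set of restrictions of $\int\chi_\alpha\hat v_\alpha(t)\,d\alpha$ to $B_{\eps^\tau}(p)$, for $t\in S$ and $|p|\leq\eps^{\tau-2\sigma}$. The balls $B'_\alpha$ that meet $B_{\eps^\tau}(p)$ have radius at most $\eps^\tau$. So the weak norms on these balls control the weak norm on $B_{\eps^\tau}(p)$, and the dependence on $\xi$ and $p$ is smooth at scale $\eps^\tau$. By Remark \ref{rem:op}, up to an error $\eps$, the set $Z$ is a union of $O(\eps^{-C\sigma})$ patches. By \eqref{local} it satisfies (1) with error $\eps^{1-C\sigma}$.

To prove (2), let $t\in S$. By Lemma \ref{lem:weak}, $|v_\alpha-v_\beta|\leq\eps^{1-C\sigma}$ in $B'_\alpha$ when $\alpha\sim\beta$. Let $v$ be the solution in $B_{R_J/2}$ with the boundary values of $\int\chi_\alpha v_\alpha\,d\alpha$. Put $f_\alpha=|v-v_\alpha|$ and $\bar f=\int\chi_\alpha f_\alpha\,d\alpha$. The $f_\alpha$ are subsolutions, so
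$$\LL\bar f\geq\int[\LL,\chi_\alpha](f_\alpha-\bar f)\,d\alpha.$$
We have $|f_\alpha-\bar f|\leq\eps^{1-C\sigma}$ in $B'_\alpha$, and $\bar f\leq\eps^{1-C\sigma}$ on the boundary. By \eqref{green} with $\Lambda=\emptyset$ and the maximum principle, $\bar f\leq\eps^{1-C\sigma}$. This gives (2) if we choose $C\sigma<\eta$. The last assertion follows from the second condition in the definition of $S$ and Lemma \ref{lem:weak}.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The number of models}\label{sec:5}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

For each integer $T$ let $\mathcal{O}_T$ be a set of solutions that are doubling in $B_1$. Write $u^i:=u(2^{-i}\cdot)/\|u\|_{2^{-i}}$. We assume the following condition.
\begin{enumerate}
\item[(S)] There is $C_*$ such that, for every $\sigma>0$, the pairs $(u^i,B_r(x))$ with $u\in\mathcal{O}_T$, $T\geq C_*\log(1/\eps)$, $6\leq i\leq2T$, $B_r(x)\subset B_2$ and $r\leq\eps^\sigma|x|$ form a tame family.
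\end{enumerate}

\begin{prop}[Entropy of rescalings]\label{prop:count}
Assume {\rm(S)}. For every $\eta>0$ there is $\delta>0$ such that, for large $T$, the set $\mathcal{O}_T$ splits into at most $e^{\eta T}$ classes, within which
$$\|u^i-v^i\|_1\leq e^{-\delta T},\quad\hbox{for}~\eta T\leq i\leq T.$$
\end{prop}

At a fixed precision this follows from Almgren's formula. We will square the precision repeatedly, and pay for each step with the small singular values of a linear operator of determinant one.

\subsection{The linearized rescaling}

Fix $u$. Define $S_iw=w(\cdot/2)/\|u^i\|_{1/2}$, so that $u^{i+1}=S_iu^i$. Let $\Pi_i$ be the orthogonal projection of $L^2(B_1)$ onto $\H_{\Lambda(u^i)}(B_1)$, and let $A_i=S_i\Pi_i$. On square summable sequences in $L^2(B_1)$ define
$$(\bA w)_i=w_i-A_{i-1}w_{i-1}.$$
For an interval of integers $I$ and $b>0$, let $D_u(I,b)$ be the largest dimension of a space of sequences supported in $I$ on which $\|\bA w\|\leq e^{-b}\|w\|$.

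\begin{lem}\label{lem:singular}
There is $C_0\geq2$ such that the following hold.
\begin{enumerate}[$(1)$]
\item $\int_0^\infty D_u(I,b)\,db\leq C_0|I|$. If $I_1,I_2,\ldots\subset I$ are disjoint, then $\sum_lD_u(I_l,b)\leq D_u(I,b-1)$.
\item Let $b$ be a large integer and $I=[p,q]$, $p>b$. There is a space $Y$ of sequences on $I$, with $\dim Y\leq D_u(I,b)+C_0$, with this property. If $w$ is a sequence on $[p-b,q]$ with $\|w\|\leq1$, and $\bA w$ has norm at most $e^{-C_0b}$ on $(p-b,q]$, then $w|_I$ is within $e^{-b}$ of $Y$.
\end{enumerate}
\end{lem}

\begin{proof}
By the Caccioppoli and Poincar\'e inequalities, the $l$th singular value of the restriction of $\H_\Lambda$ to a smaller ball is at most $Cl^{-1/(n+1)}$. Factoring through $n+2$ nested balls, we see that the $A_i$ have bounded trace norm. The compression of $\bA$ to $I$ is therefore the identity minus a nilpotent operator of trace norm at most $C|I|$. Its determinant is $1$, so its singular values satisfy $\sum\log^+(1/s_l)=\sum\log^+s_l\leq C|I|$. This gives the integral bound. The second claim in (1) holds because each index lies in the supports of at most two of the sequences $\bA w^{(l)}$, when $w^{(l)}$ is supported in $I_l$.

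In (2), the vectors $w_p$ and $A_qw_q$ are within $C^be^{-C_0b}$ of the image of the unit ball under a product of $b$ consecutive $A_i$. Such a product projects onto $\H_\Lambda(B_1)$, restricts to $B_{2^{-b}}$ and multiplies by at most $C^b$. By Lemma \ref{lem:finite}, for large $C_0$ both vectors are within $e^{-3b}$ of fixed subspaces of bounded dimension. Hence $\bA(1_Iw)$ is within $Ce^{-3b}$ of a fixed space $F$ of bounded dimension. Restrict $\bA$ to sequences supported in $I$, and let $Y_0$ be spanned by its singular vectors with singular value at most $e^{-b}$. The pseudoinverse $\bA^+$ on the remaining ones has norm at most $e^b$. Take $Y=Y_0+\bA^+F$.
\end{proof}

\subsection{Squaring the precision}

Fix $C_1$, large with respect to $C_0/c_0$.

\begin{lem}\label{lem:refine}
For every integer $k\geq6C_1$ there is $k'$ such that the following holds for all large integers $b$. Let $\mathcal{C}\subset\mathcal{O}_T$, $u_*\in\mathcal{C}$ and $I=[p,q]$, with $|I|\leq b^2$ and $D_{u_*}(I,b)\leq k$. Suppose that
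$$\|u^i-u_*^i\|_1\leq e^{-C_1b},\quad\hbox{for}~u\in\mathcal{C},~i\in[p-k'b,q+k'b]\subset[1,2T].$$
Then, for every $D$, the $u\in\mathcal{C}$ with $D_u(I,kb)=D$ split into at most $e^{Cb(D+1)}$ classes, within which $\|u^{i+1}-v^{i+1}\|_1\leq e^{-2C_1b}$ for $i\in I$. The constant $C$ does not depend on $k$.
\end{lem}

\begin{proof}
Set $\eps=e^{-8C_1kb}$ and let $\sigma$ be small depending on $k$. All indices below stay within $C_kb$ of $I$, and we take $k'$ much larger than $C_k$ and $C_*C_1k$. The operators $S_i$ and $\bA$ are those of $u_*$ until further notice. Put $\tilde u^i=c_iu^i$, where $c_p=1$ and the $c_i$ are chosen so that $\tilde u^{i+1}=S_i\tilde u^i$. Then $|c_i-1|\leq Cb^2e^{-C_1b}$, and $|\tilde u^i-u_*^i|\leq e^{-C_1b/2}$ in $B_{32}$.

\emph{One index.} Apply Proposition \ref{prop:glue} to the functions $\tilde u^{i-b-5}$, with model $u_*^{i-b-5}$, $V=\{0\}$, $\rho=\eps^{k_0}$, $\eps^\delta=e^{-C_1b/4}$ and $\eps^\tau=2^{-b}$. The side balls are tame by (S) and Remark \ref{rem:tame}(b),(d). Rescaling to the index $i$ multiplies values by at most $C^b$. We obtain a union $Z_i\subset H^{-M}(B_{32})$ of at most $\eps^{-\sigma}$ patches. Every $\tilde u^i$ is within $\eps^{3/4}$ of $Z_i$, and every point of $Z_i$ is within $\eps^{3/4}$ of a solution bounded by $\eps^{-d}$. By Remark \ref{rem:tame}(a), $M$, $d$ and the complexity are uniform.

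\emph{All indices together.} Suppose that we have simple functions $g_i(t)$, $i\in[p'-b,q]$, with $p'<p$, such that for each $u\in\mathcal{C}$ some $t$ gives $[\tilde u^i-g_i(t)]_{B_{32}}\leq E$ for all $i$. Here $\eps^{1/2}\leq E\leq Ce^{-C_1b/2}$. We start with $g_i=u_*^i$. Let $\hat v_i$ be a point of $\overline{Z_i}$ nearest to $g_i$, let $v_i$ be a corresponding solution and let $w_i=\tilde u^i-v_i$. Then $|w_i|\leq\eps^{-\sigma}E$ in $B_{16}$. By Lemma \ref{lem:lin}, $w_i$ is within $e^{-3C_0b}E$ of $\H_{\Lambda(u_*^i)}(B_2)$. Also $w_{i+1}-S_iw_i=S_iv_i-v_{i+1}$. So, with $\Xi$ the map of Lemma \ref{lem:weak} for $\Lambda(u_*^{i+1})$ and $B_2$,
$$\|(\bA w)_{i+1}-f_{i+1}\|_1\leq e^{-2C_0b}E,\qquad f_{i+1}:=\Xi(S_i\hat v_i-\hat v_{i+1}).$$
Let $\mathbf{B}$ send a sequence on $[p'-b,q]$ to the values of $\bA w$ on $(p'-b,q]$, and let $\kappa=e^{-C_0b}$. Apply \eqref{tikhonov}, and Lemma \ref{lem:singular}(2) on $[p',p-1]$ and on $I$. We find that $w-\mathbf{B}^\kappa f$, restricted to $[p',q]$, is within $e^{-2b/3}E$ of a fixed space $Y$. By Lemma \ref{lem:singular}(1), $\dim Y\leq k+C_0(p-p')/b+2C_0$, which is bounded in terms of $k$.

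We take $y\in Y$ as a new parameter. Then $\hat v_i+(\mathbf{B}^\kappa f)_i+y_i$ is a simple approximation of $\tilde u^i$ in $B_1$. After rescaling, it approximates $\tilde u^{i+5}$ in $B_{32}$ with error $e^{-b/2}E$. This step loses $b+5$ indices on the left. After at most $8C_1k$ steps the error is $\eps^{1/2}$, and we can arrange to end with the indices $[p-kb,q]$.

Form the $\hat v_i$ once more. Keep the parameters for which $[S_i\hat v_i-\hat v_{i+1}]_{B_{32}}\leq C\eps^{1/2}$ for all $i$ and the sequence $(\hat v_i)$ is within distance $1$ of $(u_*^i)$. These sequences form a union $Z$ of $O(\eps^{-C_k\sigma})\leq e^b$ patches. Every $(\tilde u^i)$ is within $\eps^{2/5}$ of a point $\zeta_u\in Z$. Every point of $Z$ is within $\eps^{2/5}$ of a sequence of solutions $(v_i)$ with $|S_iv_i-v_{i+1}|\leq\eps^{2/5}$ in $B_1$.

\emph{Counting.} Let $r=\eps^{1/4}=e^{-2C_1kb}$ and suppose that $D_u(I,kb)=D$. Take a point of $Z$ within $r$ of $\zeta_u$, with corresponding solutions $v_i$. The functions $w_i=v_i/c_i-u^i$ are bounded by $e^br$ in $B_2$. We now use Lemma \ref{lem:lin} with model $u^i$, and the operator $\bA$ of $u$. We get $\|w\|\leq e^{2b}r$, and $\|\bA w\|\leq e^{-C_0kb}r$ on $(p-kb,q]$. By Lemma \ref{lem:singular}(2) with $kb$ in place of $b$, $w|_I$ is within $e^{(2-k)b}r$ of a space of dimension at most $D+C_0$ that depends only on $u$.

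Apply Lemma \ref{lem:cover} to each patch of $Z$. Take $P$ to be the restriction to $i\in I$ and to $B_1$, with $\kappa=Ce^{(2-k)b}$ and $\rho=e^{-5C_1b}$. For large $b$ we obtain at most $e^{2b+5C_1b(D+C_0)}$ classes, within which $[\tilde u^i-\tilde v^i]_{B_1}\leq e^{-4C_1b}$ for $i\in I$. Lemma \ref{lem:weak} with $\theta=1/4$ gives $|\tilde u^i-\tilde v^i|\leq Ce^{-3C_1b}$ in $B_{1/2}$. Normalizing in $B_{1/2}$ finishes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:count}}

We choose $k$ large, then $b_0$ large, then $\delta$ small. By Almgren's formula and compactness, for each $\theta>0$ the number of $i$ with $\|u^{i+1}-u^i\|_1>\theta$ is at most $C_\theta$. The $u^i$, $i\geq1$, lie in a compact subset of $L^2(B_1)$, in which we fix a finite $e^{-C_1b_0}/4$-net. Record the exceptional indices. Record also a nearest point of the net after each of them, and once every $e^{-C_1b_0}/(4\theta)$ steps. Since $\theta$ is arbitrary, this splits $\mathcal{O}_T$ into $e^{o(T)}$ classes with precision $e^{-C_1b_0}$ on $[1,2T]$.

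We refine the classes for $b=b_0,2b_0,4b_0,\ldots$, as long as $b\leq\delta T$. Each step removes $k'b+1$ indices at both ends of the range. The total loss is less than $\min(\eta,1)T/2$ if $\delta$ is small. The final precision is at most $e^{-\delta T}$.

Write $D_u(b)=D_u([1,2T],b)$. In a class with precision $e^{-C_1b}$, choose $u_*$ that minimizes $D_{u_*}(b-1)$. Divide the new range from left to right into maximal intervals $I$ with $|I|\leq b^2$ and $D_{u_*}(I,b)\leq k$. If $|I|<b^2$ and $I$ is not the last one, adding one index makes $D_{u_*}>k$. Alternate enlarged intervals are disjoint. By Lemma \ref{lem:singular}(1), for every $u$ in the class the number of intervals is at most
$$2T/b^2+2D_u(b-1)/k+1.$$
Apply Lemma \ref{lem:refine} in each interval and take the common refinement.

To count the final classes we use weights. Give each class produced by Lemma \ref{lem:refine} with label $D$ the weight $e^{-(C+1)b(D+1)}$. For one interval these weights add up to at most $1$. Multiply the weights over all intervals and steps. The final classes that descend from one initial class then have total weight at most $1$. By Lemma \ref{lem:singular}(1), minus the logarithm of the weight of the final class of $u$ is at most
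$$(C+1)\sum_bb\Big(D_u(kb-1)+\frac{2D_u(b-1)}{k}+\frac{2T}{b^2}+1\Big)\leq C'\Big(\frac1k+\frac1{b_0}+\delta\Big)T.$$
Since $C'$ does not depend on $k$, $b_0$ or $\delta$, we can make this less than $\eta T/2$. So each initial class has at most $e^{\eta T/2}$ descendants.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Induction on the symmetries}\label{sec:6}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We prove Theorem \ref{thm:tame} by induction on $n$, so we assume it in dimensions $1,\ldots,n-1$. A solution is \emph{$(j,\kappa)$-symmetric} in a thin ball $B$ of radius $r$ if $r\|\partial_eu\|_B\leq\kappa\|u\|_B$ for all unit vectors $e$ in some $j$-dimensional subspace of $\R^n$. The theorem is a consequence of the following statement.

\begin{prop}\label{prop:main}
Let $0\leq j\leq n$, $b>0$ and $c_1=1/(10\Theta)$. Let $\F$ be a family of pairs $(u,B)$ with $u$ admissible and $(j,\eps^b)$-symmetric in $B$. Assume that the pairs $(u,B')$, where $B'\subset\frac12B$ is thin and has radius at most $\eps^{c_1b}$ times that of $B$, form a tame family. Then $\F$ is tame.
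\end{prop}

Indeed, take $j=0$ and $b=k_0/c_1$. By Remark \ref{rem:tame}(d), the family of all admissible solutions bounded by $1$ is tame, for every $m_*$. Given $\tau$, choose $m_*\geq2/\tau$. If $u$ is $m_*$-fast at $(0,\eps^{\tau/2})$, then $|u|\leq C\eps$ in $B_{\eps^\tau}$, by Corollary \ref{cor:fast}(1). Otherwise $u$ is admissible or zero in $B_{\eps^{\tau/2}}$, by Corollary \ref{cor:fast}(2). Theorem \ref{thm:tame} follows.

\begin{rem}\label{rem:her}
Suppose that Proposition \ref{prop:main} holds for a given $j$. Let $\G$ be a family of admissible pairs that contains all the thin subballs of its members. If each member is either $(j,\eps^b)$-symmetric or in a fixed tame family, then $\G$ is tame. To see it, let $\G_l$ consist of the thin balls in $\frac12B$, $(u,B)\in\G$, of relative radius at most $\eps^{lc_1b}$. For large $l$ it is tame by Remark \ref{rem:tame}(d). The proposition takes us from $\G_{l+1}$ to $\G_l$, and from $\G_1$ to $\G$.
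\end{rem}

\subsection{A splitting lemma}

Fix a subspace $W\subset\R^n$. Let $E_m(x,r)$ be the largest dimension of a subspace of $W$ in which $\partial_eu$ is $m$-fast at $(x,r)$ for all $e\neq0$. Let $l(x,r)$ be the number of $m\in[0,m_*]$ for which $u$ is $m$-fast at $(x,r)$. Define the \emph{index}
$$\ind(x,r):=l(x,r)+\sum_{m=0}^{m_*}E_m(x,r).$$
By Corollary \ref{cor:fast}(2), no term decreases when we pass from $(x,r)$ to $(x',R)$ with $R\geq Kr$ and $|x'-x|\leq R$.

\begin{lem}\label{lem:split}
There are $C_2,c_2>0$ with the following property. Let $h\in W$, $N=|h|\geq C_2$ and $R\geq N^{C_2}$. Let $u$ be admissible in $B_{KR}$, with $\ind(0,1)=\ind(0,R)$ and $l(h,2K)\geq l(0,1)$. Then $\|\partial_eu\|_1\leq N^{-c_2}\|u\|_1$ for some unit vector $e\in W$.
\end{lem}

\begin{proof}
Let $\|u\|_1=1$, $l=l(0,1)$ and $\theta=N^{-c_2}$. Suppose that $\|\partial_eu\|_1\geq\theta|e|$ for all $e\in W$. We write $w_g=u(\cdot+g)-u$.

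\emph{Step 1.} As $u$ is $l$-slow at $(0,R)$, we have $\|\nabla_xu\|_R\leq CR^{\nu_{l-1}}$. If $l=0$ this gives $\theta\leq CR^{s-1/2}$. If $l\geq1$ and some $\partial_eu$, $e\in W$, is $(l-1)$-fast at $(0,N^3)$, Corollary \ref{cor:fast}(1) gives $\theta\leq CN^CR^{-\gamma}$. Both are impossible for large $C_2$. So $l\geq1$, and all these derivatives are $(l-1)$-slow at $(0,N^3)$. In particular they satisfy a doubling inequality at the origin up to that radius. With the Caccioppoli inequality this gives, for $g,g'\in W$ and $|g|+|g'|\leq t\leq K^2N^2$,
\begin{equation}\label{translate}
\|w_g(\cdot+g')-\partial_gu\|_t\leq C\,\frac{|g|+|g'|}{t}\,\|\partial_gu\|_t.
\end{equation}
We deduce:
\begin{enumerate}
\item[$(*)$] If $|g|,|g'|\leq N^{3/2}$ and $\partial_gu$ is $m$-slow at $(0,N^3)$, then $w_g(\cdot+g')$ is $m$-slow at $(0,N^2)$.
\end{enumerate}
Otherwise the factor $4$ in Corollary \ref{cor:fast}(2) and \eqref{translate} would make $\partial_gu$ fast at $(0,KN^2)$, and hence at $(0,N^3)$.

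\emph{Step 2.} By $(*)$, $w_h$ is $(l-1)$-slow, while $u$ is $(l-1)$-fast at $(0,1)$ and at $(h,2K)$. So, for $2K\leq t\leq N$,
$$\|w_h\|_t\leq Ct^{\nu_{l-1}}(\|u\|_{2K}+\|u\|_{h,2K})\leq Ct^{-\gamma}(\|u\|_t+\|u\|_{h,t}).$$
For a large constant $t$ this gives $\|u\|_{h,t}\leq3\|u\|_t$. Hence $\|w_h\|_1\leq C$.

\emph{Step 3.} We have $E_m(0,1)=E_m(0,N^3)$. Since fastness of $\partial_eu$ is the positivity of a quadratic form in $e$, there is a decomposition $W=F_m\oplus S_m$ such that $\partial_eu$ is $m$-fast at $(0,1)$ for $0\neq e\in F_m$, and $m$-slow at $(0,N^3)$ for $e\in S_m$. Here $S_{l-1}=W$. Put $F_{-1}=W$ and $S_{-1}=\{0\}$. The conclusion of Corollary \ref{cor:fast}(1) holds for $m=-1$ and every $w\in\D$, because $\nu_{-1}+\gamma\leq0$.

We claim that for $m=l-1,\ldots,-1$ there is $h_m\in S_m$ with
\begin{equation}\label{descent}
|h_m-h|+\|w_{h_m}\|_1\leq C\theta^{-C}.
\end{equation}
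For $m=-1$ this says $N\leq C\theta^{-C}$, which is a contradiction if $c_2$ is small.

By Step 2 we can take $h_{l-1}=h$. Given $h_m$, write $h_m=h'+h''$ with $h'\in F_{m-1}$ and $h''\in S_{m-1}$. The two derivatives grow at different rates:
$$ct^{\nu_{m-1}+\gamma}\|\partial_{h'}u\|_1\leq\|\partial_{h_m}u\|_t+Ct^{\nu_{m-1}}\big(\|\partial_{h'}u\|_1+\|\partial_{h_m}u\|_1\big).$$
For a large constant $t$ we get $\theta|h'|\leq C|h_m|\leq CN$. So $|h'|,|h''|\leq N^{3/2}$.

Now let $t=C_3\max(1,|h'|)$ and $t'=C_4t$. For large $C_3$, \eqref{translate} shows that the norms of $w_{h'}$ and $\partial_{h'}u$ are within a factor $2$ at both radii. Thus $\|w_{h'}\|_{t'}\geq cC_4^{\nu_{m-1}+\gamma}\|w_{h'}\|_t$. By $(*)$, the function $w_{h_m}-w_{h'}=w_{h''}(\cdot+h')$ grows at most by the factor $CC_4^{\nu_{m-1}}$ between these radii. For large $C_4$ it follows that $\|w_{h'}\|_t\leq C\|w_{h_m}\|_{t'}$. Using $(*)$ for $w_{h_m}$,
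$$c\,\theta|h'|\,t^{\nu_{m-1}+\gamma}\leq\|w_{h'}\|_t\leq C\theta^{-C}t^{\nu_m}.$$
Since $\nu_m=\nu_{m-1}+1$, we get $t\leq C\theta^{-C}$. Finally $\|u\|_{h'',1}\leq C\|u\|_{h_m,2t}\leq C(\|u\|_{2t}+\|w_{h_m}\|_{2t})\leq C\theta^{-C}$. So $h_{m-1}=h''$ satisfies \eqref{descent}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}

We take $B=B_1$ and use downward induction on $j$.

Let $j=n$. By compactness, $u/\|u\|_1$ is close in $B_{3/4}$ to a nonzero solution that is independent of $x$. Hence $u=c(u_0+\ell)$ in $B_{1/2}$, where $c>0$ is bounded and $\ell\in\H_{\Lambda(u_0)}(B_{1/2})$ is small, with $u_0=1$ or $u_0=-|y|^{2s}$. Conversely, every such function is a solution in $B_{1/4}$. By Lemma \ref{lem:finite}, two patches suffice.

Now let $j<n$. By Remark \ref{rem:tame}(b) we may assume that the subspace $V$ of almost invariant directions is fixed. Let $W=V^\perp\cap\R^n$ and $\rho_0=\eps^{c_1b}$. When $j=0$ we may take $b=k_0/c_1$ and let $\F$ consist of all admissible solutions bounded by $1$. By the supremum bound and doubling,
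\begin{equation}\label{flat}
\sup_{B_{1/2}}|\nabla_Vu|\leq C\eps^b\|u\|_1\leq C\eps^{b/2}\|u\|_{x,t},\quad\hbox{for}~|x|\leq1/4,~\rho_0^5\leq t\leq1/4.
\end{equation}

Let $\F_I$ be the family of pairs $(u,B_r(x))$ with $(u,B_1)\in\F$, $|x|+Kr\leq1/8$ and $\ind(x,r)\leq I$. The index is bounded, so by Remark \ref{rem:tame}(c) it is enough to show that every $\F_I$ is tame. We use induction on $I$, starting from $\F_{-1}=\emptyset$.

Fix $\tau_0>0$. Let $\G$ consist of the thin subballs of $B_{\eps^{\tau_0}R}(x_0)$, for $(u,B_R(x_0))\in\F_I$. Again by Remark \ref{rem:tame}(c), it is enough to show that $\G$ is tame. Its members of radius at most $\rho_0$ are tame by hypothesis. Let $\beta=\min(c_1b,\tau_0/(5C_2))$. We increase the radius by a factor $\eps^{-\beta}$ a finite number of times. So we consider members $B_r(x)$ of $\G$ with $r\geq\rho_0$, and we may assume that their thin subballs of radius at most $\eps^\beta r$ form a tame family.

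\emph{Choice of an axis.} Among the thin balls in $B_r(x)$ with index $I$ and radius at least $\eps^{4\beta}r$, choose $B_{r_1}(x_1)$ with radius at most twice the infimum. If there are none, let $x_1=x$. We claim:
\begin{enumerate}
\item[$(**)$] Every thin ball $B_t(x')\subset B_r(x)$ with $t\geq\eps^{4\beta}r$ is in $\F_{I-1}$ or is $(j+1,\kappa)$-symmetric, where
$$\kappa=C\Big(\frac{t}{\dist(x',x_1+V)}\Big)^{c_2}+C\eps^{b/2}.$$
The last term is absent when $j=0$.
\end{enumerate}
Suppose that $\ind(x',t)=I$. Then the terms of the index are the same at $(x',t)$, $(x_1,r_1)$, $(x',R/K)$ and $(x_0,R)$. Let $x_1'$ be the point of $x_1+V$ nearest to $x'$. The factor $4$ in Corollary \ref{cor:fast}(2) and \eqref{flat} give $l(x_1',2Kt)\geq l(x_1,r_1)$. If $|x_1'-x'|\leq C_2t$ the claim is trivial. Otherwise apply Lemma \ref{lem:split} to $u(x'+t\,\cdot)$ and $h=(x_1'-x')/t$. The choice of $\beta$ ensures that $R/(Kt)\geq|h|^{C_2}$. The lemma gives an almost invariant direction in $W$, and \eqref{flat} gives those in $V$. This proves $(**)$.

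\emph{Side balls.} Fix $\sigma>0$ and consider the thin balls in $B_r(x)$ that satisfy \eqref{side}, with $x_1+V$ and $\eps^\beta r$ in place of $V$ and $\rho$. Let $B_t(x')$ be a thin subball of one of them. Either $t\leq\eps^\beta r$, or $\dist(x',x_1+V)\geq\eps^{-\sigma}t/4$. In the second case, by $(**)$, it is in $\F_{I-1}$ or it is $(j+1,\eps^{b'})$-symmetric for a fixed $b'>0$. By Remark \ref{rem:her} for $j+1$, the side balls form a tame family.

Now fix $\eta,\tau$. If $\tau\geq4\beta$ or $\dist(x,x_1+V)\geq\eps^{\tau/4}r$, then $B_{\eps^{\tau/2}r}(x)$ is a side ball and we already have $Z$. Otherwise we move the origin to the point of $x_1+V$ nearest to $x$.

\emph{Models.} If $j=0$, let $\tilde u=u$. If $j\geq1$, let $\tilde u$ be the solution in $\{|z|<r\}$ that is independent of $\xi$ and has the boundary values of $u(0,z)$. On the side of the cylinder $\{|z|<r,|\xi|<1/8\}$ we have $|u-\tilde u|\leq C\eps^b\|u\|_1$. The influence of the ends decays like $e^{-c/r}$, and $r\leq\eps^{\tau_0}$. So the same bound holds in $B_r$. By \eqref{flat} and Corollary \ref{cor:fast}(2), $\tilde u$ is admissible in a ball of radius comparable to $r$. It is therefore doubling in some $B_{cr}$, also as a solution in $n-j$ thin variables.

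Let $T=\lceil\beta\log_2(1/\eps)\rceil$, and let $\mathcal{O}_T$ be the set of all the functions $\tilde u(cr\,\cdot)$ that arise with this $T$, in $n-j$ thin variables. We check (S), writing $\eps'$ for the precision that appears there. If $j\geq1$, it follows from Theorem \ref{thm:tame} in dimension $n-j$. Let $j=0$. Then $\F_{I-1}$ does not depend on $\eps$. A thin subball of a ball in (S) either has radius at most $(\eps')^{k_0}$, or, if $C_*$ is large, corresponds to a radius $t\geq\eps^{4\beta}r$. In the second case $(**)$ shows that it is $(1,C(\eps')^{c_2\sigma})$-symmetric or has index less than $I$. Pairs $(u^i,\cdot)$ of the latter kind are bounded multiples of members of $\F_{I-1}$, because $u^i(64\,\cdot)$ is bounded and admissible in $B_1$. So (S) follows from Remarks \ref{rem:tame} and \ref{rem:her}.

Apply Proposition \ref{prop:count}, with a parameter much smaller than $\eta/\beta$ and $\tau/\beta$. Two members of a class are proportional, up to a relative error $CTe^{-\delta T}$, in every ball centered at the origin with radius between $\eps^\beta r$ and $8\eps^{\tau/4}r$. Solutions with $|u|\leq\eps$ in $B_{2\eps^{\tau/4}r}$ are covered by the patch $\{0\}$. We divide the others further according to their size in that ball, up to a factor $1+\eps^{2\delta'}$ with $\delta'$ small. This gives at most $\eps^{-\eta/2}$ classes.

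Rescale $\eps^{\tau/4}r$ to $1$. By \eqref{flat}, each class satisfies \eqref{close} with exponent $\delta'$ and $\rho=\eps^{\beta-\tau/4}$, where $u_*$ is any of its functions $\tilde u$. Its side balls are tame. By Proposition \ref{prop:glue} and Remark \ref{rem:tame}(a), each class needs at most $\eps^{-\eta/2}$ patches in $B_{\eps^\tau r}(x)$, of uniform complexity. Their union is the required set $Z$.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The two Sard theorems}\label{sec:7}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section $\eta$ is small, and constants $C$ in exponents do not depend on $\eta$.

\subsection{Proof of Theorem \ref{thm:freq}}

Take $Z$ from Theorem \ref{thm:tame} with $\tau=\eta$, and rescale $B_{\eps^\eta}$ to $B_4$. Let $Z^*$ be the set of $(\zeta,\lambda)\in Z\times[0,\lambda_0]$ with
$$[\zeta]_{B_4}\leq C,\qquad[\zeta]_{B_1}\geq\eps^{(\lambda_0+1)\eta},\qquad[X\cdot\nabla\zeta-\lambda\zeta]_{B_4}\leq C\eps^{1-\eta}.$$
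The last norm has order $d+1$. The set $Z^*$ is a union of at most $\eps^{-\eta}$ patches. Every admissible frequency $\lambda\leq\lambda_0$ occurs as a second coordinate. Indeed, a homogeneous solution with supremum $1$ in the original unit ball has, after rescaling, $[u]_{B_1}\geq c\eps^{\lambda\eta}$, by Lemma \ref{lem:weak}.

Let $(\zeta,\lambda)\in Z^*$ and let $v$ be the solution near $\zeta$. By Lemma \ref{lem:weak}, $|v|\leq\eps^{-\eta}$ and $|X\cdot\nabla v-\lambda v|\leq\eps^{1-2\eta}$ in $\overline{B_1}$. Write $\langle\cdot,\cdot\rangle$ and $|\cdot|_\partial$ for the weighted inner product and norm on $\partial B_1$. Spherical means of $v^2$ are nondecreasing, so $|v|_\partial\geq c[v]_{B_1}\geq\eps^{C\eta}$.

Let $(\zeta',\lambda')\in Z^*$ be within $r=\eps^{1/2}$ of $(\zeta,\lambda)$, with solution $v'$. Since $v\LL v=0$ and $v'\LL v\leq0$,
$$\int_{B_1}|y|^a|\nabla v|^2=\langle v,\partial_rv\rangle,\qquad\int_{B_1}|y|^a\nabla v\cdot\nabla v'\geq\langle v',\partial_rv\rangle.$$
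Therefore
\begin{align*}
0\leq\int_{B_1}|y|^a|\nabla(v-v')|^2&\leq\lambda|v|_\partial^2+\lambda'|v'|_\partial^2-2\lambda\langle v,v'\rangle+\eps^{1-C\eta}\\
&=\lambda|v-v'|_\partial^2-(\lambda-\lambda')|v'|_\partial^2+\eps^{1-C\eta}.
\end{align*}
By Lemma \ref{lem:weak}, $|v-v'|_\partial\leq\eps^{-\eta}r$. Exchanging the two points, we get $|\lambda-\lambda'|\leq\eps^{1/2-C\eta}r$. Apply Lemma \ref{lem:cover} with $P(\zeta,\lambda)=\lambda$ and $D=0$. It shows that $\mathcal{A}_{n,s}\cap[0,\lambda_0]$ is covered by $O(\eps^{-\eta})$ intervals of length $\eps^{1/2-C\eta}$. As $\eta$ is arbitrary, the theorem follows.\qed

\subsection{Proof of Theorem \ref{thm:times}}

We first note that, for the family of solutions in $B_1$ with $|u|\leq|X|^2+2\eps$, Theorem \ref{thm:tame} holds for $\tau=\eta$ with the additional bound
\begin{equation}\label{degenerate}
|v|\leq C\eps^{-\eta}(|X|^2+\eps)
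\end{equation}
for the solutions in (2). As after Proposition \ref{prop:main}, each member is either $O(\eps)$ in $B_{\eps^\eta}$ or admissible in $B_{\eps^{\eta/2}}$. By Theorem \ref{thm:tame} every family is tame, so Proposition \ref{prop:count} applies to the latter. As in Section \ref{sec:6}, it divides them into $\eps^{-\eta/2}$ classes that satisfy \eqref{close} after rescaling, with $V=\{0\}$, $\rho=\eps$ and a member as model. The last assertion of Proposition \ref{prop:glue} gives \eqref{degenerate}.

By taking a countable union, we may consider only those $t$ with a point $x_t$ in a fixed compact subset of $B_1$ such that $|U_t-\varphi|\leq C|X-x_t|^2$, with a fixed constant. Put
$$r=\eps^{4\eta/(1-2s)},\qquad h=\eps^{1/2},\qquad\omega=\eps^{(1-\nu_0)/2}.$$
Divide these $t$ into $\eps^{-C\eta}$ groups, in each of which the $x_t$ lie in one thin ball of radius $\eps^{2\eta}r/4$. Fix a group and take the center as origin. Let $q$ be the even polynomial with $\LL q=0$ whose trace is a Taylor polynomial of $\varphi$ of degree larger than $2/\eta$. By comparison, $U_t-q$ is within $\eps$ of a solution of \eqref{problem} in $B_{2\eps^\eta}$. Centered at $x_t$ and with $\eps^\eta$ rescaled to $1$, this solution belongs to the family above.

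Take the corresponding $Z$ and rescale once more, so that the original radius $\eps^{2\eta}$ becomes $4$. Now $|x_t|\leq r$. After increasing the order, Taylor's formula shows that the points
$$\big(\zeta(\cdot-x),\omega x\big)\in H^{-M}(B_3)\times\R^n,\qquad\zeta\in Z,~|x|\leq r,$$
form a union of at most $\eps^{-\eta}$ patches, up to an error $\eps$ in the first coordinate. By \cite{KP}, a semialgebraic set of bounded complexity splits into boundedly many pieces, in each of which two points are joined by a path of length at most $C$ times their distance. We show that the parameters $t$ that fall in one piece lie in a short interval.

Take two points of a piece at distance at most $\omega h$. Their base points satisfy $|x-x'|\leq h$. The difference $w$ of the corresponding translated solutions satisfies $\|w\|_{x,1}\leq\eps^{-\eta}\omega h$, by Lemma \ref{lem:weak}, and $\|w\|_{x,h}\leq C\eps^{1-\eta}$, by \eqref{degenerate}. Since $\eps h^{-\nu_0}=\omega h$, Lemma \ref{lem:three} gives
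$$\|w\|_r\leq C\|w\|_{x,2r}\leq C\eps^{-\eta}r^{\nu_0}\omega h.$$
Now let $t<t'$ fall in the same piece. Let $w$ be the rescaling of $U_{t'}-U_t$ and let $S=\sup_{B_3}w$. Adding the last estimate along a path of length at most $C(S+\omega)$, we get
$$\|w\|_r\leq C\eps^{-\eta}r^{\nu_0}(S+\omega).$$

On the other hand, $w\geq0$ belongs to $\D$. Harnack chains give $w\leq C|y|^{-C}w(0,1)$ in $B_4$. The local bound for subsolutions in terms of a small power then gives $S\leq Cw(0,1)$. By Hopf's lemma for $\LL$, $w\geq cS|y|^{2s}$ in $B_1$. Thus $\|w\|_r\geq cSr^{2s}$. As $r^{\nu_0-2s}=\eps^{2\eta}$, we conclude that $S\leq\omega$ for small $\eps$.

In the original variables, the Harnack inequality and Hopf's lemma give $U_{t'}-U_t\geq c(t'-t)|y|^{2s}$ on compact sets. So $t'-t\leq\eps^{-C\eta}\omega$. The parameters under consideration are therefore covered by $\eps^{-C\eta}$ intervals of length $\eps^{(1-\nu_0)/2-C\eta}$. Since $\nu_0<1$ and $\eta$ is arbitrary, they form a set of dimension zero.\qed

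\begin{thebibliography}{99}

\bibitem{ACS} I. Athanasopoulos, L. A. Caffarelli and S. Salsa, The structure of the free boundary for lower dimensional obstacle problems, \textit{Amer. J. Math.} \textbf{130} (2008).

\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \textit{Real Algebraic Geometry}, Springer, 1998.

\bibitem{CSS} L. A. Caffarelli, S. Salsa and L. Silvestre, Regularity estimates for the solution and the free boundary of the obstacle problem for the fractional Laplacian, \textit{Invent. Math.} \textbf{171} (2008).

\bibitem{CSi} L. A. Caffarelli and L. Silvestre, An extension problem related to the fractional Laplacian, \textit{Comm. Partial Differential Equations} \textbf{32} (2007).

\bibitem{CSt} L. A. Caffarelli and P. R. Stinga, Fractional elliptic equations, Caccioppoli estimates and regularity, \textit{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} \textbf{33} (2016).

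\bibitem{Car} M. Carducci, Epiperimetric inequalities in the obstacle problem for the fractional Laplacian, \textit{Calc. Var. Partial Differential Equations} \textbf{63} (2024).

\bibitem{CC} M. Carducci and R. Colombo, Generic regularity of free boundaries in the obstacle problem for the fractional Laplacian, arXiv:2412.16066.

\bibitem{CEGS} B. Chazelle, H. Edelsbrunner, L. Guibas and M. Sharir, A singly exponential stratification scheme for real semi-algebraic varieties and its applications, \textit{Theoret. Comput. Sci.} \textbf{84} (1991).

\bibitem{CN} J. Cheeger and A. Naber, Quantitative stratification and the regularity of harmonic maps and minimal currents, \textit{Comm. Pure Appl. Math.} \textbf{66} (2013).

\bibitem{CM} T. H. Colding and W. P. Minicozzi II, Harmonic functions on manifolds, \textit{Ann. of Math.} \textbf{146} (1997).

\bibitem{CSV} M. Colombo, L. Spolaor and B. Velichkov, Direct epiperimetric inequalities for the thin obstacle problem and applications, \textit{Comm. Pure Appl. Math.} \textbf{73} (2020).

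\bibitem{Ei} S. Eilertsen, On weighted positivity and the Wiener regularity of a boundary point for the fractional Laplacian, \textit{Ark. Mat.} \textbf{38} (2000).

\bibitem{FKS} E. B. Fabes, C. E. Kenig and R. P. Serapioni, The local regularity of solutions of degenerate elliptic equations, \textit{Comm. Partial Differential Equations} \textbf{7} (1982).

\bibitem{FJ} X. Fern\'andez-Real and Y. Jhaveri, On the singular set in the thin obstacle problem: higher order blow-ups and the very thin obstacle problem, \textit{Anal. PDE} \textbf{14} (2021).

\bibitem{FR} X. Fern\'andez-Real and X. Ros-Oton, Free boundary regularity for almost every solution to the Signorini problem, \textit{Arch. Ration. Mech. Anal.} \textbf{240} (2021).

\bibitem{FT} X. Fern\'andez-Real and C. Torres-Latorre, Generic regularity of free boundaries for the thin obstacle problem, \textit{Adv. Math.} \textbf{433} (2023).

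\bibitem{FRS} A. Figalli, X. Ros-Oton and J. Serra, Generic regularity of free boundaries for the obstacle problem, \textit{Publ. Math. Inst. Hautes \'Etudes Sci.} \textbf{132} (2020).

\bibitem{FS} M. Focardi and E. Spadaro, On the measure and the structure of the free boundary of the lower dimensional obstacle problem, \textit{Arch. Ration. Mech. Anal.} \textbf{230} (2018).

\bibitem{FSa1} F. Franceschini and O. Savin, A note on the frequency gaps between integers in the thin obstacle problem, arXiv:2412.13425.

\bibitem{FSa2} F. Franceschini and O. Savin, Solutions to the thin obstacle problem with non-2D frequency, arXiv:2504.16486.

\bibitem{Six} \textit{Generic regularity for the classical obstacle problem in dimension six}, arXiv:2612.20733.

\bibitem{Gr} M. Gromov, Entropy, homology and semialgebraic geometry, \textit{Ast\'erisque} \textbf{145--146} (1987).

\bibitem{JN} Y. Jhaveri and R. Neumayer, Higher regularity of the free boundary in the obstacle problem for the fractional Laplacian, \textit{Adv. Math.} \textbf{311} (2017).

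\bibitem{Kim} S. Kim, Generic regularity for the classical obstacle problem in dimension five, arXiv:2611.39276.

\bibitem{KRS} H. Koch, A. R\"uland and W. Shi, Higher regularity for the fractional thin obstacle problem, \textit{New York J. Math.} \textbf{25} (2019).

\bibitem{KP} K. Kurdyka and A. Parusi\'nski, Quasi-convex decomposition in o-minimal structures. Application to the gradient conjecture, \textit{Adv. Stud. Pure Math.} \textbf{43} (2006).

\bibitem{LRT} A. Lerario, L. Rizzi and D. Tiberio, Sard properties for polynomial maps in infinite dimension, arXiv:2407.02296.

\bibitem{Ru} A. R\"uland, Unique continuation for fractional Schr\"odinger equations with rough potentials, \textit{Comm. Partial Differential Equations} \textbf{40} (2015).

\bibitem{SY} O. Savin and H. Yu, On the fine regularity of the singular set in the nonlinear obstacle problem, arXiv:2101.11759.

\bibitem{ST} P. R. Stinga and J. L. Torrea, Extension problem and Harnack's inequality for some fractional operators, \textit{Comm. Partial Differential Equations} \textbf{35} (2010).

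\bibitem{Y1} Y. Yomdin, Volume growth and entropy, \textit{Israel J. Math.} \textbf{57} (1987).

\bibitem{Y2} Y. Yomdin, Semialgebraic complexity of functions, \textit{J. Complexity} \textbf{21} (2005).

\end{thebibliography}

\end{document}
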